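\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\re}{\mathrm{Re}\,}
\newcommand{\im}{\mathrm{Im}\,}
\newcommand{\M}{\mathbf{M}}
\newcommand{\m}{\mathfrak{m}}
\begin{document}
\begin{center}
\Large{Almost Calibrated Lagrangians and\\ Non-existence of Special Lagrangian Cycles}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\begin{abstract}
In this paper, we show that the Thomas-Yau conjecture, stated without a Floer-theoretic hypothesis, fails already at the level of homology.
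For each $n\ge 3$ and $\epsilon>0$, we construct a compact Calabi-Yau $n$-fold which contains no special Lagrangian integral cycle of any phase, although it contains an embedded Lagrangian submanifold which is flow-stable in the sense of Thomas-Yau and whose Lagrangian angle is smaller than $\epsilon$.
We also show that the expected decomposition into special Lagrangian cycles fails for an open set of Calabi-Yau structures on a simply connected threefold.
No Lagrangian mean curvature flow with surgeries starting from these submanifolds exists for all time.
\end{abstract}

\section{Introduction}
A special Lagrangian submanifold minimizes volume in its homology class \cite{HL}, and the geometric approach to mirror symmetry is built on such submanifolds \cite{SYZ}.
The main problem about them is existence.
Thomas \cite{Th} and Thomas-Yau \cite{TY} proposed that the mean curvature flow deforms a stable Lagrangian submanifold to a special one, and that an unstable one breaks into stable pieces.

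In non-flat manifolds, the flow is best understood in the presence of symmetry.
Konno \cite{K} used moment maps to construct explicit flows in ALE spaces of type $A_n$ and described their singularities.
Lotay-Oliveira \cite{LO1,LO2} proved versions of the conjecture for circle-invariant surfaces.
Neves \cite{N2} showed that singularities occur in every Hamiltonian isotopy class of surfaces, and singularities have since been analyzed in \cite{LSS,Sz,SS}.
However, a singularity of the flow does not by itself prevent special Lagrangians from existing.
Joyce \cite{J} reformulated the conjecture so that surgeries and singular limits are allowed.

Any version of this program which applies to all embedded almost calibrated Lagrangians would imply the following statement, in which special Lagrangian cycles may have arbitrary singularities, multiplicities and phases.
\begin{quote}
$(*)$ If $L$ is a closed embedded almost calibrated Lagrangian submanifold of a compact Calabi-Yau manifold, then $L$ is homologous to a sum of special Lagrangian integral cycles of total mass at most $\vol(L)$.
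\end{quote}
For K3 surfaces $(*)$ is true.
Indeed, a connected $L$ satisfies $[L]^2\ge -2$, so its class is effective after a hyperK\"ahler rotation, by the Riemann-Roch theorem.
In particular, the classes without special Lagrangian representatives studied by Wolfson \cite{W} and Micallef-Wolfson \cite{MW} do not contradict $(*)$.
In general dimension, a statement of this kind appears in the preprint \cite[Theorem 13.3]{CW}.
On the other hand, it is suggested in \cite{Th,TY} that one should perhaps assume the Floer cohomology of $L$ to be unobstructed in the sense of \cite{FOOO}, and Joyce \cite{J} and Li \cite{Li} do assume this.
To our knowledge, no embedded almost calibrated example has shown that an extra hypothesis is needed in $(*)$.

In this paper, we show that $(*)$ is false in every dimension $n\ge3$.
Our first result is the following. Its detailed form is Theorem \ref{product}.
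\begin{theorem}\label{main1}
For each $n\ge 3$ and $\epsilon>0$, there exist a compact Calabi-Yau $n$-fold $M$ and a closed connected embedded Lagrangian submanifold $L\subset M$ such that the following holds.
\\
$(1)$ The Lagrangian angle of $L$ satisfies $|\theta|<\epsilon$.
\\
$(2)$ $M$ contains no non-zero special Lagrangian integral cycle of any phase.
\\
$(3)$ $L$ satisfies both the phase condition and the volume condition of Thomas-Yau {\rm \cite[Section 7]{TY}}.
\end{theorem}

Here $M$ is the product of a K3 surface and a flat torus, and its K\"ahler class depends on $\epsilon$.
Our second result shows that $(*)$ cannot be saved by assuming full holonomy or a generic Calabi-Yau structure.
It is proved as Theorem \ref{strict}.
\begin{theorem}\label{main2}
There exist a simply connected compact Calabi-Yau threefold $X$ and a constant $c>0$ with the following property.
For each $\epsilon>0$, there is a non-empty open set of Calabi-Yau structures on $X$, each of which admits a closed connected embedded Lagrangian submanifold $L$ with $|\theta|<\epsilon$ such that every sum of special Lagrangian integral cycles homologous to $L$ has total mass greater than $(1+c)\vol(L)$.
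\end{theorem}

In both cases, the mean curvature flow starting from $L$ cannot be continued for all time by any surgeries which preserve the homology class and do not increase the volume.
See Proposition \ref{lifetime}.

The construction goes as follows.
We start from a chain $C_1,C_2,C_3$ of special Lagrangian spheres in a K3 surface and the class $\gamma=2[C_1]+[C_2]+2[C_3]$.
As in \cite{W,MW}, a small change of the K\"ahler class keeps $\gamma$ Lagrangian and destroys its special Lagrangian representatives.
The class $\gamma$ still contains immersed almost calibrated surfaces, but their double points cannot be removed.
The new point is that they can be removed after taking the product with a circle.
We choose the two sheets over $C_j\times S^1$, for $j=1,3$, so that they meet along an additional circle which links the unwanted double circles.
A surgery along this circle creates a closed 1-form, and the deformation by this form separates the sheets.
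Products with a circle were used to obtain embedded Lagrangians in \cite{ALP}, but that construction has non-zero Maslov class.

We expect that the Floer cohomology of our Lagrangians is obstructed, but we do not prove this.
Thus we do not claim a counterexample to the conjectures in \cite{J,Li}.
Our results show that unobstructedness cannot be dropped from Joyce's conjecture, even for embedded Lagrangians with nearly constant angle, and even if only the homological conclusion is wanted.

The paper is organized as follows.
Section 2 contains the general construction of embedded Lagrangians.
Section 3 relates special Lagrangian cycles to flows with surgeries.
In Section 4, we apply the construction to a K3 surface and prove Theorem \ref{main1}.
In Section 5, we pass to a Borcea-Voisin threefold and prove Theorem \ref{main2}.

\section{Constructions of almost calibrated Lagrangian submanifolds}

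A {\it Calabi-Yau structure} on a $2n$-manifold $M$ consists of a complex structure $I$, a K\"ahler form $\omega$ and a holomorphic volume form $\Omega$ such that, at each point, $(\omega,\Omega)$ is isomorphic to $(\sum dx_j\wedge dy_j,\ dz_1\wedge\dots\wedge dz_n)$ on $\C^n$.
On an oriented immersed Lagrangian submanifold $L$ we have $\Omega|_L=e^{\ii\theta}\vol_L$.
The function $\theta\colon L\to\R/2\pi\Z$ is the {\it Lagrangian angle}, and the mean curvature vector satisfies $|\mathcal{H}|=|d\theta|$.
We call $L$ {\it almost calibrated} if $\theta$ takes values in an open arc of length $\pi$, and {\it special Lagrangian with the phase} $\phi$ if $\theta\equiv\phi$.

Throughout the paper we set
$$
E=\C/(\Z+\ii\Z),\qquad A=\{0<\im z<\tfrac12\}\subset E,\qquad \ell=\{\im z=\tfrac14\}\subset A.
$$
We give $E$ the standard K\"ahler form $\omega_E$ and the form $dz$.
Thus $\ell$ is a special Lagrangian circle of length $1$ with the phase $0$.

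\begin{theorem}\label{construction}
Let $(Y,I,\omega_Y,\Omega_Y)$ be a Calabi-Yau $2$-fold.
Let $C_1,\dots,C_r$, $r\ge2$, be closed connected embedded special Lagrangian surfaces with the phase $0$.
Suppose that they meet transversally, that no three have a common point, and that their union is connected.
Fix $m_j\in\{1,2\}$ and set $\gamma=\sum_j m_j[C_j]$.
Then, for each $\epsilon>0$, there exists a closed connected oriented embedded Lagrangian submanifold $L\subset Y\times A$ such that the following holds.
\\
$(1)$ $|\theta|<\epsilon$ on $L$.
\\
$(2)$ $[L]=\gamma\times[\ell]$.
\\
$(3)$ If $\eta\in H^2(Y;\R)$ satisfies $\langle\eta,\gamma\rangle=0$, then its pull-back to $H^2(L;\R)$ is zero.
\end{theorem}

\subsection{Surgeries with small Lagrangian angle}
We need a form of Lagrangian surgery \cite{P} which controls the angle.
A {\it special pair} in $\C^k$ is a pair of transverse linear special Lagrangian subspaces with the phase $0$.

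\begin{lemma}\label{neck}
Let $P_1,P_2$ be a special pair in $\C^k$, where $k=2$ or $3$.
For each $\epsilon>0$, there exists an oriented properly embedded Lagrangian submanifold $\mathcal{N}\cong S^{k-1}\times\R$ with $|\theta|<\epsilon$ which coincides with $P_1\cup P_2$ outside a compact set.
\end{lemma}
{\it Proof.}
First we recall that there is an exact special Lagrangian $S^{k-1}\times\R$ asymptotic to $P_1\cup P_2$.
If $k=2$, then after a hyperK\"ahler rotation there are linear complex coordinates $\zeta_1,\zeta_2$ whose axes are $P_1,P_2$ and in which $\omega=\re(d\zeta_1\wedge d\zeta_2)$.
We take the conic $\zeta_1\zeta_2=1$, on which $\re(\zeta_1d\zeta_2)=d\log|\zeta_2|$.
If $k=3$, we may assume $P_1=\R^3$ and $P_2=\mathrm{diag}(e^{\ii\phi_j})\R^3$ with $0<\phi_j<\pi$.
Then $\sum\phi_j$ is $\pi$ or $2\pi$, and after interchanging the planes it is $\pi$.
We take the Lawlor neck \cite{La} for these angles, which is simply connected.

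In both cases we orient the neck by $\re\Omega$.
Its ends are graphs over $P_1,P_2$ of exact 1-forms $df$ with $|df|=O(\rho^{1-k})$ and $|\nabla df|=O(\rho^{-k})$, where $\rho$ is the distance from the origin.
So $f=O(\log\rho)$.
Replace $f$ by $\chi(\rho/R)f$, where $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$.
On $\{\rho\ge R\}$ the new gradient is $O(R^{-1}\log R)$ and the new Hessian is $O(R^{-2}\log R)$.
The claim follows for large $R$. \hfill $\Box$

Let $B$ be a point and $k=3$, or let $B$ be a Riemannian circle and $k=2$.
Denote by $\Omega_0$ the standard holomorphic volume form on the flat space $T^*B\times\C^k$.

\begin{lemma}\label{surgery}
Let $L_0$ be an oriented immersed Lagrangian submanifold of a Calabi-Yau $3$-fold $M$, and let $0<\epsilon<\pi/4$.
Let $\Phi$ be a symplectomorphism from a neighborhood of $B\times\{0\}$ in $T^*B\times\C^k$ onto an open subset of $M$, under which $L_0$ corresponds, with its orientation, to $B\times(P_1\cup P_2)$ for a special pair $P_1,P_2$.
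Suppose that $\Phi^*\Omega-\Omega_0$ has comass less than $\sin\epsilon$ along $B\times\{0\}$.
If we replace $B\times(P_1\cup P_2)$ by $B\times t\mathcal{N}$ for small $t>0$, then $|\theta|<2\epsilon$ holds on the part which has been changed.
\end{lemma}
{\it Proof.}
For small $t$, the change takes place where the comass bound holds.
On a unit tangent $3$-vector of $B\times t\mathcal{N}$, the value of $\Omega_0$ is $e^{\ii\theta_0}$ with $|\theta_0|<\epsilon$.
The value of $\Phi^*\Omega$ differs from it by less than $\sin\epsilon$, and its argument is $\theta$. \hfill $\Box$

\subsection{Functions with prescribed critical circles}
Lemma \ref{surgery} will apply to the intersection of the zero section with the graph of $du$ at saddles of $u$, but not at local extrema.
So we need functions with few local extrema.

\begin{lemma}\label{function}
Let $N$ be a closed connected oriented $3$-manifold.
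Let $a$ be a finite union of circles and let $b,c_+,c_-$ be circles, all disjointly embedded in $N$.
Fix tubular coordinates $(s,x_1,x_2)$ around $b$ and $c_\pm$.
Let $u_0$ be a function defined near $a$, which vanishes on $a$ and has no critical points.
Then there exists $u\in C^\infty(N)$ such that
$$
u=u_0\ \text{ near }a,\qquad u=x_1^2-x_2^2\ \text{ near }b,\qquad u=\pm(1-x_1^2-x_2^2)\ \text{ near }c_\pm,
$$
and all critical points outside $b\cup c_+\cup c_-$ are non-degenerate of index $1$ or $2$.
\end{lemma}
{\it Proof.}
Extend the given germs to a function $f$ such that $0$ is a regular value on $N\setminus b$.
For small $\nu>0$, the only critical value of $f$ in $[-\nu,\nu]$ is $0$.
So $N_\pm=\{\pm f>0\}$ deformation retracts onto the compact manifold $\{\pm f\ge\nu\}$, and has finitely many components.

Firstly, we make $N_+$ and $N_-$ connected.
If $N_+$ is disconnected, join two of its components by an embedded arc which avoids the given circles and is transverse to $f^{-1}(0)$.
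Some subarc passes through $N_-$ and joins two different components of $N_+$.
Modify $f$ near this subarc so that a thin tube around it is added to $N_+$, keeping $0$ regular there.
This decreases the number of components of $N_+$.
It does not change that of $N_-$, because removing a tubular neighborhood of an arc does not disconnect a $3$-manifold.
We repeat this until $N_+$ is connected, and then do the same for $N_-$.

Secondly, take $\nu$ as above for the new $f$, and let $W$ be $\{f\ge\nu\}$ minus a thin open tube $\{x_1^2+x_2^2<\rho^2\}$ around $c_+$.
It is a connected cobordism between two non-empty surfaces, on which $f=\nu$ and $f=1-\rho^2$, respectively.
Choose a Morse function $W\to[\nu,1-\rho^2]$ which equals $f$ near the boundary.
By \cite[Theorem 8.1]{Mi}, its critical points of index $0$ can be cancelled against critical points of index $1$, and those of index $3$ against those of index $2$, without changing it near the boundary.
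Replace $f|_W$ by the result, and treat $\{f\le-\nu\}$ in the same way. \hfill $\Box$

\subsection{Proof of Theorem \ref{construction}}
We may assume $\epsilon<\pi/2$.
Set $N_j=C_j\times\ell$, which is special Lagrangian with the phase $0$.
We choose Weinstein neighborhoods so that, along the zero section, a covector corresponds to $I$ applied to its metric dual.
Then oriented coordinates $x$ on $N_j$ give Darboux coordinates $x+\ii y$, and $\Omega$ is standard at those points of $N_j$ where the coordinates $x$ are orthonormal.

At each point $p\in C_i\cap C_j$, fix Darboux coordinates on $Y$ centered at $p$, in which $C_i,C_j$ form a special pair and $\Omega_Y$ is standard at $p$.
To obtain them, start from a Weinstein chart for $C_i$ as above.
Take linear symplectic coordinates $(X,X')$ with $C_i=\{X'=0\}$ and $T_pC_j=\{X=0\}$.
Then $C_j=\{X=dG(X')\}$ with $G=O(|X'|^3)$, and we replace $X$ by $X-dG(X')$.

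\medskip\noindent
{\it Step 1. The second sheets.}
Fix $j$ with $m_j=2$.
Let $a\subset N_j$ be the union of the circles $\{p\}\times\ell$ over the intersection points $p\in C_j$.
Near each of them, let $u_0$ be the restriction of a linear function of the Darboux coordinates at $p$ which does not vanish identically on $C_j$.

Take a small closed disc $\Delta_j\subset C_j$ which contains no intersection point.
In a ball inside $\Delta_j\times\ell$, choose an embedded closed disc $D$ with boundary $b$, and two disjoint circles $c_\pm$, each of which meets $D$ transversally in exactly one point, interior to $D$.
Choose oriented tubular coordinates $(s,x_1,x_2)$ around $b$ and $c_\pm$.
Around $b$ we require that they are orthonormal along $b$ and that $D=\{x_2=0,\ x_1\ge0\}$.

Let $u$ be given by Lemma \ref{function}.
We compose $u$ with a diffeomorphism supported near its isolated critical points.
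By the Morse lemma, we can arrange in this way that these points do not lie on $D$, and that near each of them
\begin{equation}\label{saddle}
u=\mathrm{const}\pm\tfrac12(x_1^2+x_2^2-2x_3^2)
\end{equation}
in oriented coordinates which are orthonormal at the point.

Extend $u$ to a function $h$ near $N_j$.
We take $h$ to be constant on the cotangent fibers near the critical set of $u$, and equal to the above linear functions near $a$.
Let $\psi_\delta$ be its Hamiltonian flow, with the sign chosen so that $N_j'=\psi_\delta(N_j)$ is the graph of $\delta\,du+O(\delta^2)$.
Near the critical set, $N_j'$ is exactly the graph of $\delta\,du$.
Near $a$, the map $\psi_\delta$ is the product of a translation in the Darboux coordinates and the identity of $E$.

We call the submanifolds $N_j$ and $N_j'$ the {\it sheets}.
There are $m_j$ sheets over $C_j$, and their Lagrangian angles are $O(\delta)$.
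For small $\delta>0$, their union has no triple points, and its double points are the following:
\\
$(a)$ circles $\{q\}\times\ell$ with $q$ near a point $p\in C_i\cap C_j$, one for each choice of a sheet over $C_i$ and a sheet over $C_j$,
\\
$(b)$ the circles $b$,
\\
$(c)$ the isolated critical points of the functions $u$,
\\
$(d)$ the circles $c_\pm$.

\medskip\noindent
{\it Step 2. Surgeries.}
We check that, for small $\delta$, Lemma \ref{surgery} applies to $(a)$, $(b)$ and $(c)$, with $\epsilon/2$ in place of $\epsilon$.

In case $(a)$, the two sheets form a translate of a special pair times $\ell$, and $\Omega$ differs from the standard form by $O(\delta)$ along the circle.
In case $(b)$, the sheets are the products of $b$ with $\{y=0\}$ and $\{y=2\delta(x_1,-x_2)\}$.
These planes form a special pair, and $\Omega$ is standard along $b$.
In case $(c)$, by (\ref{saddle}), the sheets are $\{y=0\}$ and $\{y=\pm\delta(x_1,x_2,-2x_3)\}$.
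We replace $(x_3,y_3)$ by $(\lambda x_3,\lambda^{-1}y_3)$, where $\lambda=\sqrt{1-\delta^2}$.
This changes $\Omega$ by $O(\delta^2)$, and the second plane becomes
$$
y=\pm\Big(\delta x_1,\ \delta x_2,\ -\frac{2\delta}{1-\delta^2}x_3\Big).
$$
Its phase is $0$, because $\arctan\frac{2\delta}{1-\delta^2}=2\arctan\delta$.

After these surgeries we obtain a Lagrangian immersion $F_0\colon L'\to Y\times A$ of a closed oriented $3$-manifold with $|\theta|<\epsilon$, whose only double points are the circles $(d)$.
The necks of type $(a)$ join all the sheets, so $L'$ is connected.
The surgeries take place in disjoint tubular neighborhoods of points and circles, whose third homology vanishes.
Hence $F_0$ represents $\gamma\times[\ell]$.

\medskip\noindent
{\it Step 3. Restriction of cohomology classes.}
We show that $F_0$ satisfies $(3)$.
We identify each sheet over $C_j$ with $C_j\times\ell$, using $\psi_\delta$ for the second one.
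Consider the circles $\{q\}\times\ell$ in the sheets, where $q$ lies outside $\Delta_j$, outside the projections of the surgery regions of type $(a)$, and outside small discs around the projections of the points $(c)$.
Any two such circles in the same sheet are homologous in $L'$, since the allowed set of $q$ is connected.
Near the circles $(a)$, both the sheets and the necks are products with $\ell$.
Therefore all these circles, in all the sheets, represent the same class $f\in H_1(L')$.

Let $V$ be a regular neighborhood of $\bigcup_jC_j$, so that $H^2(V)=\bigoplus_jH^2(C_j)$.
For each $j$, choose a small disc in $C_j$ consisting of allowed points.
Let $\tau_j$ be the closed $2$-form on $V$ obtained by pulling back, along the normal discs, a $2$-form of integral $1$ supported in this disc.
These choices can be made before $\delta$ and the sizes of the necks are fixed, and we may assume $F_0(L')\subset V\times A$.
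The pull-back of $\tau_j$ to $L'$ is supported in $m_j$ solid tori, and is Poincar\'e dual to $m_jf$.
Since $\eta|_V=\sum_j\langle\eta,[C_j]\rangle[\tau_j]$, the pull-back of $\eta$ is Poincar\'e dual to
$$
\sum_jm_j\langle\eta,[C_j]\rangle f=\langle\eta,\gamma\rangle f.
$$
This proves $(3)$ for $F_0$.

\medskip\noindent
{\it Step 4. Removal of the remaining double circles.}
For each $j$ with $m_j=2$, we construct a $2$-cycle $\Sigma_j$ in $L'$.
Near $b$, the discs $D\subset N_j$ and $\psi_\delta(D)\subset N_j'$ are the products of $b$ with a ray in $P_1$ and a ray in $P_2$, respectively.
Cut off these rays outside the surgery region, and join their endpoints by an arc in the neck $t\mathcal{N}$.
Let $\Sigma_j$ consist of the two truncated discs and the product of $b$ with this arc.
It avoids all the other surgery regions.

If $\Sigma_j$ contains $D$ with its orientation, then it contains $\psi_\delta(D)$ with the opposite orientation.
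Let $c$ be one of the circles $c_\pm\subset N_j$, and let $c',c''\subset L'$ be its two preimages, both oriented by $\partial_s$.
Since $c$ meets $D$ once, we have
$$
\Sigma_j\cdot c'=-\Sigma_j\cdot c''=\pm1 .
$$
The other cycles $\Sigma_i$ do not meet $c'$ or $c''$.
Let $\xi$ be a closed $1$-form on $L'$ which is Poincar\'e dual to $\sum_j\Sigma_j$.
After adding an exact form, we may assume that, for each $c$, the function $\xi(\partial_s)$ is a non-zero constant on $c'$ and the opposite constant on $c''$.

Using a Weinstein neighborhood of the immersion $F_0$, we obtain Lagrangian immersions $F_t$ with $\omega(\partial_tF_t,dF_t(\cdot))=\xi$ at $t=0$.
Near $c$, let $\sigma$ be the cotangent coordinate conjugate to $s$.
It vanishes on both sheets, and $\partial_s$ is tangent to both.
Since $\omega(\cdot,\partial_s)=-d\sigma$, we have
\begin{equation}\label{separate}
\sigma\circ F_t=-t\,\xi(\partial_s)+O(t^2)
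\end{equation}
on fixed neighborhoods of $c'$ and $c''$.

We claim that $F_t$ is injective for small $t>0$.
Otherwise there are $t_k\to0$ and $p_k\ne p_k'$ with $F_{t_k}(p_k)=F_{t_k}(p_k')$.
We may assume $p_k\to p$ and $p_k'\to p'$.
Since $F_0$ is an immersion, $p\ne p'$.
So, after interchanging them, $p\in c'$ and $p'\in c''$ for some $c$.
By (\ref{separate}), $\sigma$ has opposite signs at $F_{t_k}(p_k)$ and $F_{t_k}(p_k')$ for large $k$, which is a contradiction.

Thus $L=F_t(L')$ is embedded for small $t>0$.
The properties $(1)$, $(2)$ and $(3)$ are preserved by this small deformation. \hfill $\Box$

\medskip
The property $(3)$ allows us to change the K\"ahler class, by the following standard fact.
\begin{lemma}\label{moser}
Let $L$ be a closed embedded Lagrangian submanifold with $|\theta|<\epsilon$.
Let $(I',\omega',\Omega')$ be a Calabi-Yau structure which is sufficiently $C^\infty$-close to the given one near $L$, and suppose that $\omega'|_L$ is exact.
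Then $L$ has a small perturbation which is embedded, is Lagrangian for $\omega'$, and satisfies $|\theta|<\epsilon$ for $\Omega'$.
\end{lemma}
{\it Proof.}
By Hodge theory on $L$ and the homotopy formula, $\omega'-\omega$ has a small primitive on a tubular neighborhood of $L$.
Moser's argument gives an embedding $\varphi$ of a smaller neighborhood, close to the inclusion, with $\varphi^*\omega'=\omega$.
We take $\varphi(L)$. \hfill $\Box$

\section{Special Lagrangian cycles and mean curvature flows}
In this section $M$ is a compact Calabi-Yau $n$-fold.
An {\it integral cycle} is an integral $n$-current $S$ with $\partial S=0$.
We denote its mass by $\M(S)$ and set $Z(S)=S(\Omega)$, so that $|Z(S)|\le\M(S)$.

\begin{definition}
{\rm An integral cycle $S$ is a} special Lagrangian cycle with the phase $\phi$ {\rm if $Z(S)=e^{\ii\phi}\M(S)$.
For $\Gamma\in H_n(M;\R)$, we denote by $\m(\Gamma)\in[0,\infty]$ the infimum of $\sum_j\M(S_j)$ over all finite families of special Lagrangian cycles, with arbitrary phases, such that $\sum_j[S_j]=\Gamma$.}
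\end{definition}

By \cite{HL}, almost every tangent plane of such a cycle is special Lagrangian with the phase $\phi$.
The statement $(*)$ implies $\m([L])\le\vol(L)$.

\begin{lemma}\label{compact}
Consider a sequence of Calabi-Yau structures which converges smoothly to the given one, with masses $\M_k$ and periods $Z_k$.
Suppose that, for each $k$, there are finitely many integral cycles $S_{k,j}$ with
$$
\sum_j[S_{k,j}]=\Gamma,\qquad \sum_j\M_k(S_{k,j})\le V,\qquad |Z_k(S_{k,j})|\ge(1-\epsilon_k)\M_k(S_{k,j}),
$$
where $\epsilon_k\to0$.
Then $\m(\Gamma)\le V$.
In particular, $\m(\Gamma)$ is lower semicontinuous in the Calabi-Yau structure.
\end{lemma}
{\it Proof.}
For large $k$, a non-zero $S_{k,j}$ has non-zero period.
So it represents a non-zero point of the integral lattice in $H_n(M;\R)$, and its mass has a uniform positive lower bound.
Hence the number of non-zero terms is bounded.
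By the Federer-Fleming compactness theorem, we may assume that this number is constant and that $S_{k,j}$ converges to an integral cycle $S_j$ for each $j$.
Lower semicontinuity of mass gives $\M(S_j)\le|Z(S_j)|$ and $\sum_j\M(S_j)\le V$.
Since $\sum_j[S_j]=\Gamma$, the claim follows. \hfill $\Box$

\begin{definition}
{\rm Let $L$ be a closed oriented Lagrangian submanifold. A} flow with surgeries {\rm starting from $L$ is a family $\{T_t\}_{t\in[0,\tau)}$ of integral cycles homologous to $L$, with $T_0=L$, such that the following holds for almost every $t$.
\\
$(i)$ $T_t$ is the current defined by a proper oriented Lagrangian immersion $L_t\to M\setminus K_t$, where $K_t$ is a closed set of $(n-1)$-dimensional Hausdorff measure zero.
\\
$(ii)$ $\vol(L_t)+\int_0^t\int_{L_{t'}}|\mathcal{H}|^2\,dt'\le\vol(L)$.}
\end{definition}

This includes every piecewise smooth Lagrangian mean curvature flow whose surgeries preserve the homology class and do not increase the volume.
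The next proof slices by the Lagrangian angle, as in the work of Neves \cite{N1}.

\begin{proposition}\label{lifetime}
If $\m([L])>\vol(L)$, then there exists $\tau_0<\infty$ such that every flow with surgeries starting from $L$ satisfies $\tau\le\tau_0$.
\end{proposition}
{\it Proof.}
We show that there exists $c>0$ such that $\int|\mathcal{H}|\ge c$ for every cycle as in $(i)$ which is homologous to $L$ and has volume at most $\vol(L)$.
Then $(ii)$ and the Cauchy-Schwarz inequality give $\tau\le\vol(L)^2/c^2$.

Assume that $T_k$ is a sequence of such cycles with $\int|d\theta|\to0$.
Fix an integer $m\ge5$ and divide $\R/2\pi\Z$ into $m$ equal arcs.
By the coarea formula, we can choose in each arc a regular value of $\theta$ so that the volumes of the level sets tend to $0$ as $k\to\infty$.
These values cut $T_k$ into rectifiable currents $T_{k,1},\dots,T_{k,m}$ with $|\theta-2\pi j/m|\le2\pi/m$ on $T_{k,j}$.
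The boundary of $T_{k,j}$ is given by two of the level sets, because a flat $(n-1)$-chain supported in a set of $(n-1)$-dimensional measure zero vanishes \cite[4.1.20]{F}.
So a subsequence of $T_{k,j}$ converges to an integral cycle $S_{m,j}$, and we have
$$
\sum_j[S_{m,j}]=[L],\qquad \sum_j\M(S_{m,j})\le\vol(L),\qquad |Z(S_{m,j})|\ge\cos\frac{2\pi}{m}\,\M(S_{m,j}).
$$
Letting $m\to\infty$, we obtain $\m([L])\le\vol(L)$ from Lemma \ref{compact}.
This is a contradiction. \hfill $\Box$

\section{Examples in products of K3 surfaces and tori}
In this section we apply Theorem \ref{construction} to a chain of three spheres and prove Theorem \ref{main1}.

\subsection{A K3 surface with a chain of type $A_3$}\label{K3}
Let $\Lambda=U^{\oplus3}\oplus E_8(-1)^{\oplus2}$ be the K3 lattice.
A {\it root} is a vector of square $-2$.
We identify homology and cohomology by Poincar\'e duality.
We use the following facts; see \cite[Chapter VIII]{BHPV} and \cite{Y}.
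\\
(K1) Let $\kappa,\alpha,\beta\in\Lambda_\R$ be pairwise orthogonal with the same positive square, and suppose that no root is orthogonal to all three.
Then there is a marked K3 surface with a Calabi-Yau structure such that $[\omega]=\kappa$ and $[\Omega]=\alpha+\ii\beta$.
\\
(K2) This surface has a complex structure $J$ with the K\"ahler form $\re\Omega$ and the holomorphic $2$-form $\im\Omega+\ii\omega$.
The $J$-complex tangent lines are the special Lagrangian planes with the phase $0$.
The Picard lattice of $J$ is $\Lambda\cap\{\kappa,\beta\}^\perp$.
\\
(K3) A class $\eta\in\{\kappa,\beta\}^\perp$ is K\"ahler for $J$ if $\eta^2>0$, $\eta\cdot\alpha>0$, and $\eta\cdot v>0$ for each root $v$ in the Picard lattice with $\alpha\cdot v>0$.

Define an involution $\iota$ of $\Lambda$ by
$$
\iota(x_1,x_2,x_3;y,y')=(x_1,-x_2,-x_3;y',y).
$$
Its eigenlattices $\Lambda^+\cong U\oplus E_8(-2)$ and $\Lambda^-$ have signatures $(1,9)$ and $(2,10)$, respectively.
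Take roots $e,e'\in E_8(-1)$ with $e\cdot e'=1$, and $w\in U$ with $w^2=2$. Set
$$
v_1=(0,0,0;e,0),\qquad v_2=(0,w,0;e',-e'),\qquad v_3=(0,0,0;0,-e).
$$
These are roots with $v_1\cdot v_2=v_2\cdot v_3=1$ and $v_1\cdot v_3=0$.
They span a primitive sublattice $R\cong A_3(-1)$, and we have $\iota v_1=-v_3$ and $\iota v_2=-v_2$.
If we set $d=v_1+v_2+v_3$, then $R\cap\Lambda^-$ is spanned by the orthogonal roots $v_2$ and $d$.
Define
\begin{equation}\label{gamma}
\gamma=2v_1+v_2+2v_3=2d-v_2\in\Lambda^-.
\end{equation}
It is primitive, and $\gamma^2=-10$.

The spaces $\Lambda^+_\R\cap R^\perp$ and $\Lambda^-_\R\cap R^\perp$ have signatures $(1,8)$ and $(2,8)$.
Choose in them vectors $\kappa_0$ and $\beta$ of positive square, avoiding countably many hyperplanes, so that
\begin{equation}\label{pic}
\Lambda^-\cap\beta^\perp=R\cap\Lambda^-,\qquad \Lambda\cap\{\kappa_0,\beta\}^\perp=R.
\end{equation}
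Next we choose $\alpha$ in the $11$-dimensional space $\Lambda^-_\R\cap\beta^\perp$.
The conditions $\alpha^2>0$ and $\alpha\cdot v_j>0$ for $j=1,2,3$ define a non-empty open set.
Indeed, it contains $\alpha_0-t(3d+v_2)$ for small $t>0$, where $\alpha_0$ is a vector of positive square orthogonal to $R$.
We choose $\alpha$ in this set, outside the countably many subspaces $\mathrm{span}_\R\{v,\beta,\gamma\}$ with $v\in\Lambda$.
By (\ref{pic}), $\beta$ is not a multiple of a rational vector.
Since $\beta\cdot\gamma=0$, it follows that
\begin{equation}\label{generic}
\Lambda\cap\mathrm{span}_\R\{\alpha,\beta,\gamma\}=\Z\gamma.
\end{equation}
Finally, we rescale so that $\kappa_0^2=\alpha^2=\beta^2$, and set $Z_0=\alpha\cdot\gamma>0$.

No root of $R$ is orthogonal to $\alpha$.
By (\ref{pic}) and (K1), we obtain a K3 surface $(Y,I,\omega_{\kappa_0},\Omega_Y)$ with these periods.

\begin{lemma}\label{chain}
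The classes $v_1,v_2,v_3$ are represented by special Lagrangian spheres $C_1,C_2,C_3$ which satisfy the assumptions of Theorem \ref{construction}.
\end{lemma}
{\it Proof.}
The Picard lattice of $(Y,J)$ is $R$, and $\alpha$ is a K\"ahler class.
By the adjunction formula, every irreducible curve is a smooth rational curve whose class is a positive root of $R$.
By the Riemann-Roch theorem, each $v_j$ is effective.
Since $v_j$ is a simple root, it is represented by an irreducible curve $C_j$.
The intersection numbers show that $C_1\cap C_3=\emptyset$ and that $C_2$ meets each of $C_1,C_3$ transversally in one point.
The claim follows from (K2). \hfill $\Box$

\subsection{Deformations of the K\"ahler class}
We keep $I$ and $\Omega_Y$ fixed.
Let $\mathcal{K}$ be the set of K\"ahler classes $\kappa$ of $(Y,I)$ with $\kappa^2=\kappa_0^2$.
By Yau's theorem, each $\kappa\in\mathcal{K}$ contains a unique form $\omega_\kappa$ such that $(I,\omega_\kappa,\Omega_Y)$ is a Calabi-Yau structure, and $\omega_\kappa$ depends smoothly on $\kappa$.
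Let $J_\kappa$ be the corresponding complex structure in (K2).

\begin{lemma}\label{kahler}
$(1)$ $\kappa_0$ lies in the closure of each of the sets
\begin{align*}
\mathcal{K}_1&=\{\kappa\in\mathcal{K}~|~\kappa\cdot\gamma=0,\ \ \kappa\cdot v\notin\Z\ \text{ for each }v\in\Lambda\setminus\Z\gamma\},\\
\mathcal{K}_2&=\{\kappa\in\mathcal{K}\cap\Lambda^+_\R~|~\Lambda\cap\kappa^\perp=\Lambda^-\}.
\end{align*}
$(2)$ If $\kappa\in\mathcal{K}_1\cup\mathcal{K}_2$, then $(Y,J_\kappa)$ has a K\"ahler class $\eta$ with $\eta\cdot\gamma=0$.
\end{lemma}
{\it Proof.}
$(1)$ Consider the hyperboloid $\kappa^2=\kappa_0^2$ in the space $\{\alpha,\beta,\gamma\}^\perp$ of signature $(1,18)$.
A neighborhood of $\kappa_0$ in it is contained in $\mathcal{K}$.
By (\ref{generic}), each $v\in\Lambda\setminus\Z\gamma$ defines a non-zero linear function on this space, and its level sets have measure zero in the hyperboloid.
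This proves the claim for $\mathcal{K}_1$.
For $\mathcal{K}_2$ we argue in the same way in $\Lambda^+_\R$.
\\
$(2)$ The Picard lattice of $J_\kappa$ is $\Z\gamma$ if $\kappa\in\mathcal{K}_1$, and $\Z v_2\oplus\Z d$ if $\kappa\in\mathcal{K}_2$.
Let $\alpha'$ be the component of $\alpha$ orthogonal to this lattice.
Since the lattice is negative definite, $\alpha'\cdot\alpha=(\alpha')^2>0$.
In the first case it has no roots, so $\eta=\alpha'$ is K\"ahler by (K3).
In the second case, the roots on which $\alpha$ is positive are $v_2$ and $d$.
Set $\eta=\alpha'-t(2v_2+d)$ for small $t>0$.
Then $\eta\cdot v_2=4t$ and $\eta\cdot d=2t$.
So $\eta$ is K\"ahler by (K3), and $\eta\cdot\gamma=0$ by (\ref{gamma}). \hfill $\Box$

For $n\ge3$, let $T=E^{n-2}$, with the standard forms $\omega_T$ and $\Omega_T$.
We denote by $M_\kappa$ the manifold $Y\times T$ with the Calabi-Yau structure $(\omega_\kappa+\omega_T,\ \Omega_Y\wedge\Omega_T)$.
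For an integral cycle $S$, let $[S]_2\in H_2(Y;\Z)\otimes H_{n-2}(T;\Z)$ be the corresponding K\"unneth component of its class.

\begin{proposition}\label{nonexistence}
If $\kappa\in\mathcal{K}_1\cup\mathcal{K}_2$, then $M_\kappa$ contains no non-zero special Lagrangian cycle $S$ with $[S]_2=\gamma\otimes\zeta$ for some $\zeta\in H_{n-2}(T;\Z)$.
\end{proposition}
{\it Proof.}
Assume that $S$ is such a cycle with the phase $\phi$, and set $\rho=\re(e^{-\ii\phi}\Omega_T)$.
The pair $(-\omega_\kappa+\omega_T,\ \overline{\Omega}_Y\wedge\Omega_T)$ is another Calabi-Yau structure with the same metric.
Since $\int_\gamma\Omega_Y=Z_0$ is real, $S$ has the same period for both structures.
So it is special Lagrangian with the phase $\phi$ for both.

Therefore both $\omega_\kappa$ and $\omega_T$ vanish on almost every tangent plane $P$ of $S$.
The projections $P_Y$ and $P_T$ of $P$ are isotropic, so their dimensions are at most $2$ and $n-2$.
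Hence $P=P_Y\oplus P_T$, and both summands are Lagrangian.
Evaluating on unit multivectors, we have
$$
\Omega_Y(P_Y)\,\Omega_T(P_T)=e^{\ii\phi}=\overline{\Omega_Y(P_Y)}\,\Omega_T(P_T).
$$
So we can orient the summands so that $\Omega_Y(P_Y)=1$ and $\rho(P_T)=1$.
By (K2), $P_Y$ is a $J_\kappa$-complex line.

Let $\widetilde{\eta}$ be a K\"ahler form in the class $\eta$ of Lemma \ref{kahler} $(2)$.
Then $\widetilde{\eta}\wedge\rho$ is positive on $P$, and we obtain
$$
0<S(\widetilde{\eta}\wedge\rho)=(\eta\cdot\gamma)\int_\zeta\rho=0 .
$$
This is a contradiction. \hfill $\Box$

\subsection{Calabi-Yau manifolds without special Lagrangian cycles}
\begin{theorem}\label{product}
Let $n\ge3$ and $0<\epsilon<\pi/3$.
If $\kappa\in\mathcal{K}_1$ is sufficiently close to $\kappa_0$, then the following holds.
\\
$(1)$ $M_\kappa$ contains a closed connected embedded Lagrangian submanifold $L$ with $|\theta|<\epsilon$ and $Z(L)=Z_0$.
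\\
$(2)$ $M_\kappa$ contains no non-zero special Lagrangian cycle. In particular, $\m([L])=\infty$.
\\
$(3)$ Let $L_1,L_2$ be closed oriented Lagrangian submanifolds with non-zero periods and $[L_1]+[L_2]=[L]$.
Then $\re Z(L_i)\le0$ for some $i$, and $|Z(L_1)|+|Z(L_2)|>\vol(L)$.
\end{theorem}
{\it Proof.}
$(1)$ Apply Theorem \ref{construction} to the spheres in Lemma \ref{chain} with $(m_1,m_2,m_3)=(2,1,2)$.
The form $\omega_E$ is exact on $A$, and $\kappa\cdot\gamma=0$.
So, by Theorem \ref{construction} $(3)$, $\omega_\kappa+\omega_E$ is exact on the resulting submanifold.
For $\kappa$ close to $\kappa_0$, we perturb it by Lemma \ref{moser} and take the product with $\ell^{n-3}$.
\\
$(2)$ Let $S$ be any integral cycle whose tangent planes are Lagrangian almost everywhere.
Let $\chi$ be a closed $(n-2)$-form on $T$ with integral periods, and let $v\in\Lambda$ be the contraction of $[S]_2$ with $[\chi]$.
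Then
$$
\kappa\cdot v=S(\omega_\kappa\wedge\chi)=-S(\omega_T\wedge\chi)\in\Z .
$$
Since $\kappa\in\mathcal{K}_1$, we have $v\in\Z\gamma$.
Hence $[S]_2=\gamma\otimes\zeta$ for some $\zeta\in H_{n-2}(T;\Z)$, and the claim follows from Proposition \ref{nonexistence}.
\\
$(3)$ The periods of $\Omega_T$ are Gaussian integers.
By the proof of $(2)$, we have $Z(L_i)=Z_0g_i$ for non-zero Gaussian integers $g_1,g_2$ with $g_1+g_2=1$.
Their real parts cannot both be positive.
Moreover,
$$
|Z(L_1)|+|Z(L_2)|\ge2Z_0>\frac{Z_0}{\cos\epsilon}\ge\vol(L).
$$
\hfill $\Box$

The two conditions of Thomas-Yau concern graded connected sums $L_1\#L_2$ which are Hamiltonian isotopic to $L$; see \cite[Section 7]{TY} and \cite[Definition 1.1]{N2}.
The first requires that the interval between the phases of $Z(L_1)$ and $Z(L_2)$ is not contained in $(\inf_L\theta,\sup_L\theta)$.
The second requires that $\vol(L)\le|Z(L_1)|+|Z(L_2)|$.
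Both follow from $(3)$.
Thus Theorem \ref{main1} is proved.

\section{Examples in simply connected Calabi-Yau threefolds}
In this section we transplant the Lagrangian submanifolds of Section 4 to a threefold with holonomy $SU(3)$.
We set $n=3$ and $M=Y\times E$.

\subsection{A Borcea-Voisin threefold}
The involution $\iota$ of $\Lambda$ fixes $\kappa_0$ and reverses $[\Omega_Y]$.
By the Torelli theorem, it is induced by a holomorphic involution of $(Y,I)$, which we also denote by $\iota$.
It preserves $\omega_\kappa$ for each $\kappa\in\mathcal{K}_2$.
Its fixed point set is a disjoint union of smooth curves.
This set is not empty, because the invariant lattice of a free involution is $U(2)\oplus E_8(-2)$, which does not contain $U$.

Set $\sigma=\iota\times(-1)\colon M\to M$.
It preserves $\Omega=\Omega_Y\wedge dz$, and its fixed point set $F$ is a disjoint union of smooth compact complex curves.
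Let $\pi\colon X\to M/\sigma$ be the blow-up along $F$, with the exceptional divisor $\mathcal{E}$.
This is the construction of Borcea \cite{Bo} and Voisin \cite{V}.
The manifold $X$ is projective, and $\Omega$ induces a holomorphic volume form $\Omega_X$ on it.
The orbifold fundamental group $\Z^2\rtimes\Z_2$ of $M/\sigma$ is generated by elements which have fixed points, so $X$ is simply connected.
Hence every Calabi-Yau structure on $X$ has holonomy $SU(3)$.
We set
$$
X^\circ=X\setminus\mathcal{E}=(M\setminus F)/\sigma .
$$

Fix $\kappa\in\mathcal{K}_2$.
For small $t>0$, the class $\pi^*[\omega_\kappa+\omega_E]-t[\mathcal{E}]$ is K\"ahler.
Let $\omega_t$ be its Ricci-flat representative.
We use the following theorem of Tosatti \cite{To}; see also \cite{CT} and \cite[Section 1]{RZ}.
If K\"ahler classes on a crepant resolution of a projective Calabi-Yau orbifold with $h^{2,0}=0$ converge to the pull-back of a K\"ahler class, then their Ricci-flat metrics converge to the Ricci-flat orbifold metric in that class, smoothly on compact subsets of the regular part.
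Thus, with normalizing constants $\lambda_t\to1$, we have Calabi-Yau structures $(\omega_t,\lambda_t\Omega_X)$ such that
\begin{equation}\label{convergence}
(\omega_t,\lambda_t\Omega_X)\longrightarrow(\omega_\kappa+\omega_E,\Omega)\quad\text{in }C^\infty_{\mathrm{loc}}(X^\circ)\text{ as }t\to0 .
\end{equation}

Since $A\cap(-A)=\emptyset$, we regard $Y\times A$ as an open subset of both $M$ and $X^\circ$.
Let $\Gamma\in H_3(M;\R)$ and $\Gamma_X\in H_3(X;\R)$ be the images of $\gamma\times[\ell]$.
The class $\Gamma$ is $\sigma$-invariant, and its period is $Z_0$.
We write $\m_\kappa$ and $\m_t$ for the function $\m$ on $M_\kappa$ and on $(X,\omega_t,\lambda_t\Omega_X)$, respectively.

\subsection{Special Lagrangian cycles near the orbifold limit}
\begin{lemma}\label{gap}
There exists $c_0>0$ such that $\m_\kappa(2\Gamma)\ge2(1+c_0)Z_0$ for all $\kappa\in\mathcal{K}_2$ in a fixed neighborhood of $\kappa_0$.
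\end{lemma}
{\it Proof.}
For $\kappa$ in a compact neighborhood of $\kappa_0$, the metrics are uniformly equivalent.
So only finitely many classes contain an integral cycle of mass at most $4Z_0$ for one of them.
The periods of these classes do not depend on $\kappa$.
Choose $c_0\in(0,1)$ so that, on each of them, $|Z|-\re Z$ is either $0$ or at least $2c_0Z_0$.

Assume that $2\Gamma=\sum_j[S_j]$, where the $S_j$ are special Lagrangian cycles of total mass less than $2(1+c_0)Z_0$.
Then $\sum_j(|Z(S_j)|-\re Z(S_j))<2c_0Z_0$, so all the $S_j$ have the phase $0$.
Hence $\sum_jS_j$ is a special Lagrangian cycle in the class $\gamma\times2[\ell]$.
This contradicts Proposition \ref{nonexistence}. \hfill $\Box$

\begin{lemma}\label{limit}
For each $\kappa\in\mathcal{K}_2$, we have $\displaystyle\liminf_{t\to0}\m_t(\Gamma_X)\ge\tfrac12\m_\kappa(2\Gamma)$.
\end{lemma}
{\it Proof.}
For a compactly supported form $\chi$ on $X^\circ$, we denote its lift to $M$ by $\widehat{\chi}$.
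We first show that no mass is lost in the exceptional divisor.
\begin{claim}\label{noloss}
Let $t_k\to0$, and let $S_k$ be special Lagrangian cycles for $\omega_{t_k}$ with bounded mass.
After passing to a subsequence, there exists a $\sigma$-invariant special Lagrangian cycle $S$ in $M_\kappa$ such that
$$
2S_k(\chi)=S(\widehat{\chi}),\qquad 2\M(S_k)=\lambda_{t_k}\M(S)
$$
for all $k$ and all closed compactly supported $3$-forms $\chi$ on $X^\circ$.
\end{claim}
{\it Proof.}
We may assume that the phases converge to some $\phi$.
Restrict $S_k$ to $X^\circ$ and lift it to $M\setminus F$.
By (\ref{convergence}) and the compactness theorem, a subsequence converges to a $\sigma$-invariant locally integral cycle $S$ in $M\setminus F$.
It has finite mass and is calibrated by $\re(e^{-\ii\phi}\Omega)$.

Regard $S$ as a rectifiable current in $M$.
Then $\partial S$ is a flat $2$-cycle supported in the real surface $F$.
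By the constancy theorem \cite[4.1.31]{F}, $\partial S=\sum_ia_i[F_i]$, where the $F_i$ are the components of $F$.
Set $\omega=\omega_\kappa+\omega_E$.
Since $S$ is Lagrangian, we have, for each $f\in C^\infty(M)$,
$$
0=S(df\wedge\omega)=\sum_ia_i\int_{F_i}f\omega .
$$
As the $F_i$ are complex curves, all $a_i$ vanish.
So $S$ is a special Lagrangian cycle in $M_\kappa$.

By construction, $2S_k(\chi)\to S(\widehat{\chi})$.
Apply this to forms representing an integral basis of the finite-dimensional space $H^3_c(X^\circ;\R)$.
For these forms the numbers $S_k(\chi)$ are integers, so they are constant for large $k$.
This gives the first equality.

Since $\Omega_X$ restricts to zero on the complex surface $\mathcal{E}$, it is cohomologous on $X$ to a complex-valued closed form $\chi_0$ with compact support in $X^\circ$.
Then $\widehat{\chi}_0$ and $\Omega$ are cohomologous on $M\setminus F$.
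They are also cohomologous on $M$, because $F$ has real codimension $4$ and so $H^3(M)\to H^3(M\setminus F)$ is injective.
Therefore
$$
2\M(S_k)=2\lambda_{t_k}|S_k(\chi_0)|=\lambda_{t_k}|S(\Omega)|=\lambda_{t_k}\M(S).
$$
This proves Claim \ref{noloss}. \hfill $\Box$

Now suppose that $t_k\to0$ and $\Gamma_X=\sum_j[S_{k,j}]$, where the $S_{k,j}$ are non-zero special Lagrangian cycles for $\omega_{t_k}$ of total mass at most $V$.
By the second equality in the claim, no sequence of such cycles with $k\to\infty$ has mass tending to $0$.
So the number of terms is bounded, and we may assume that it is constant.
Applying the claim for each $j$, we obtain $\sigma$-invariant special Lagrangian cycles $S_j$ in $M_\kappa$ with
$$
\sum_j\M(S_j)\le2V,\qquad \sum_jS_j(\widehat{\chi})=2\langle[\chi],\Gamma_X\rangle=2\langle[\widehat{\chi}],\Gamma\rangle .
$$
Since $H^3(F)=0$, every $\sigma$-invariant class in $H^3(M;\R)$ is represented by some $\widehat{\chi}$.
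As $\sum_j[S_j]$ and $\Gamma$ are $\sigma$-invariant, we have $\sum_j[S_j]=2\Gamma$.
Hence $\m_\kappa(2\Gamma)\le2V$, and Lemma \ref{limit} follows. \hfill $\Box$

\subsection{An open set of Calabi-Yau structures}
\begin{theorem}\label{strict}
Set $c=c_0/2$.
For each $\epsilon>0$, there exists a non-empty set of Calabi-Yau structures on the smooth manifold $X$, open in the $C^\infty$-topology, such that each of them admits a closed connected embedded Lagrangian submanifold $L$ with
$$
|\theta|<\epsilon,\qquad \m([L])>(1+c)\vol(L).
$$
\end{theorem}
{\it Proof.}
We may assume that $\epsilon$ is so small that $1+c<(1+c_0)\cos\epsilon$.
Every $\kappa\in\mathcal{K}_2$ is orthogonal to $\gamma$.
So, as in the proof of Theorem \ref{product} $(1)$, we can fix $\kappa\in\mathcal{K}_2$ close to $\kappa_0$ and an embedded Lagrangian submanifold $L\subset Y\times A\subset M_\kappa$ which satisfies $(1)$, $(2)$ and $(3)$ of Theorem \ref{construction}.
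Since $\vol(L)\le Z_0/\cos\epsilon$, Lemmas \ref{gap} and \ref{limit} give
\begin{equation}\label{final}
(1+c)\vol(L)<(1+c_0)Z_0\le\liminf_{t\to0}\m_t(\Gamma_X).
\end{equation}

We show that the restriction $H^2(X;\R)\to H^2(L;\R)$ is zero.
Since $F$ has real codimension $4$, this map factors through
$$
H^2(X^\circ;\R)=H^2(M;\R)^\sigma=\Lambda^+_\R\oplus H^2(E;\R).
$$
The first summand is orthogonal to $\gamma$, so it restricts to zero by Theorem \ref{construction} $(3)$.
The second restricts to zero on $Y\times A$.

Therefore Lemma \ref{moser} applies to every Calabi-Yau structure on $X$ which is close to $(\omega_\kappa+\omega_E,\Omega)$ near $L$.
By (\ref{convergence}) and (\ref{final}), for small $t>0$ we obtain an embedded Lagrangian submanifold $L_t$ of $(X,\omega_t,\lambda_t\Omega_X)$ in the class $\Gamma_X$, with $|\theta|<\epsilon$ and $\m_t(\Gamma_X)>(1+c)\vol(L_t)$.
Fix such $t$.
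By Lemma \ref{moser} and the lower semicontinuity in Lemma \ref{compact}, the same conclusion holds for all Calabi-Yau structures sufficiently close to this one. \hfill $\Box$

This proves Theorem \ref{main2}.
By Proposition \ref{lifetime}, every flow with surgeries starting from a Lagrangian submanifold in Theorem \ref{product} or Theorem \ref{strict} has a bounded lifetime.

\end{document}
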